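\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\renewcommand{\thethm}{\ifnum\value{section}>0 \thesection.\arabic{thm}\else\arabic{thm}\fi}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rems}{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\Zhat{\widehat{\mathbb Z}}\def\Qbar{\overline{\mathbb Q}}
\def\M{\mathcal M}\def\D{\mathcal D}
\def\s{\mathfrak s}\def\g{\mathfrak g}
\DeclareMathOperator{\Cer}{Cer}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
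\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\alg}{\mathrm{alg}}\newcommand{\tors}{\mathrm{tors}}\newcommand{\amp}{\mathrm{amp}}

\begin{document}
\title[Ceresa cycles modulo algebraic equivalence]{Ceresa cycles modulo algebraic equivalence, homotheties, and point counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\geq 3$. We study the curves of genus $g$ whose Ceresa cycle is torsion modulo algebraic equivalence. We prove that, outside a proper closed subset of $\M_g$, these curves are defined over $\Qbar$ and only $O(T^\varepsilon)$ of them have Faltings height at most $T$. No bound is placed on the degree of the field of definition. The same holds on every subvariety with full monodromy and nontorsion Ceresa normal function, such as the trigonal locus. Together with the height inequality of Gao and Zhang, this gives a dense Zariski open subset of $\M_g$ on which every Ceresa cycle is nontorsion in the Chow group, and on which every Hodge generic curve has nontorsion Ceresa cycle modulo algebraic equivalence. The main new ingredient is a bound, polynomial in the degree and the height, for the order of the transcendental part of the Abel--Jacobi class of an algebraically torsion cycle on an abelian variety.
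\end{abstract}
\maketitle

Let $C$ be a smooth, projective, connected complex curve of genus $g\geq3$ with Jacobian $J$. A divisor $e$ of degree $1$ determines an embedding $i_e\colon C\to J$ and the homologically trivial cycle
\[ \Cer_e(C)=[i_e(C)]-[-1]^*[i_e(C)]\in\CH_1(J). \]
We write $\Cer(C)$ when $(2g-2)e$ is canonical. The class of $\Cer_e(C)$ modulo algebraic equivalence does not depend on $e$. We call a cycle \emph{algebraically torsion} if a nonzero multiple of it is algebraically equivalent to zero. Let
\[ \M_g^{\tors}\subset\M_g^{\alg}\subset\M_g(\C) \]
be the sets of curves for which $\Cer(C)$ is torsion in the Chow group, respectively algebraically torsion. Ceresa \cite{Cer} proved that $\M_g^{\alg}$ is contained in a countable union of proper subvarieties. A statement of this kind allows the union to contain every curve defined over $\Qbar$. Our main theorem shows that, away from a single proper subvariety, $\M_g^{\alg}$ contains very few such curves.

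Let $h(C)$ be the stable logarithmic Faltings height of $J$. Let $\nu$ be the Ceresa normal function, recalled in Section~\ref{sec:AJ}.

\begin{thm}\label{thm:main}
Let $g\geq3$ and let $X\subset\M_g$ be an irreducible subvariety defined over $\Qbar$. Assume that the monodromy of $X$ is Zariski dense in $\Sp_{2g}$ and that $\nu$ is not torsion on $X$. Then there is a dense Zariski open subset $U\subset X$, defined over $\Qbar$, with the following properties.
\begin{enumerate}
\item Every point of $U(\C)\cap\M_g^{\alg}$ is defined over $\Qbar$.
\item For every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that, for all $T\geq1$,
\[ \#\{[C]\in U(\Qbar)\cap\M_g^{\alg}: h(C)\leq T\}\leq c_\varepsilon T^{\varepsilon}. \]
\item Every $[C]$ in the set in (2) has field of moduli of degree at most $c_\varepsilon T^\varepsilon$.
\end{enumerate}
\end{thm}

\begin{rems}
The set in (2) contains curves over number fields of all degrees, so even its finiteness does not follow from Northcott's theorem. For comparison, $\M_3$ has exponentially many $\Q$-points of height at most $T$.
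\end{rems}

\begin{rems}
The hypotheses hold for $X=\M_g$ and for the closure of every nonempty locus of $d$-gonal curves with $d\geq3$. These subvarieties strictly contain the hyperelliptic locus, so their monodromy is Zariski dense by \cite{ACa} and $\nu$ is nontorsion on them by \cite{PiZu}. The second hypothesis does not follow from the first, even for non-hyperelliptic families \cite{Two}.
\end{rems}

Theorem~\ref{thm:main} turns height bounds into finiteness statements. Call $C$ \emph{Hodge generic} if the Mumford--Tate group of $J$ is $\GSp_{2g}$.

\begin{thm}\label{thm:finite}
For every $g\geq3$ there is a dense Zariski open subset $U\subset\M_g$ with the following properties.
\begin{enumerate}
\item $\Cer(C)$ is nontorsion in the Chow group for every $[C]\in U(\C)$.
\item $\Cer(C)$ is nontorsion modulo algebraic equivalence for every Hodge generic $[C]\in U(\C)$.
\item Fix a complex abelian variety $A_0$, possibly zero. Only finitely many curves in $U(\C)\cap\M_g^{\alg}$ have Jacobian isogenous to the product of $A_0$ with a (possibly zero) abelian variety of CM type.
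\end{enumerate}
\end{thm}

\begin{rems}
Bhatnagar, Devadas, D'Nelly-Warady and Srinivasan \cite[Theorem~2]{BDDS} construct families of ramified covers of genus $g$ curves, of dimension less than $g$, on which the Ceresa cycle is nontorsion on a dense Zariski open set. Having nontorsion Ceresa cycle is inherited by covers. Hence, for $g\geq3$, Theorem~\ref{thm:finite}(1) gives this conclusion on the whole of every Hurwitz space of covers of genus $g$ curves. This includes \'etale covers, for which the shadow used in \cite{BDDS} vanishes.
\end{rems}

Both theorems rest on a result about arbitrary cycles on abelian varieties. Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K\subset\C$, and put
\[ M=M(A/K)=\max\{2,[K:\Q],h(A)\},\qquad L=H^{2r-1}(A(\C),\Z(r)). \]
Let $\pi$ be the Hodge projector of $L_\Q$ whose kernel is the largest sub-Hodge structure of level one.

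\begin{thm}\label{thm:order}
There are a constant $c$ depending only on $g$ and an integer $1\leq b\leq M^c$ with the following properties. The endomorphism $b\pi$ preserves $L$, and $(b\pi)(\AJ(z))=0$ for every algebraically torsion cycle $z$ of codimension $r$ on $A$ that is defined over $K$.
\end{thm}

Gao and Zhang \cite{GZ}, Hain \cite{Hai}, and Kerr and Tayou \cite{KT} proved that $\M_g^{\tors}$ meets some dense Zariski open subset of $\M_g$ in a countable set. Gao and Zhang also showed that this set has bounded height, and so has finitely many points of each degree. The families in \cite{BDDS} are treated by passing from the Ceresa cycle to a point on an abelian variety, where the relative Manin--Mumford theorem \cite{GH} applies. Neither method sees algebraic equivalence, because an algebraically trivial cycle can have nonzero height and can give rise to points of infinite order. The difference is real: Laga and Shnidman \cite{LS} show that all Picard curves lie in $\M_3^{\alg}$, while the very general one does not lie in $\M_3^{\tors}$. For nonvanishing results based on semistable reduction, see Shnidman and Sweeting \cite{SS1,SS2}.

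\subsection*{Overview of proof strategy}
We follow the method of Pila--Zannier \cite{PZ} and Masser--Zannier \cite{MZ}, in the form given to it by Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}. A curve in $\M_g^{\alg}$ determines two rational data: the projector $\pi$, and the image under $\pi$ of the Betti coordinates of $\nu$. Theorem~\ref{thm:order} bounds the heights of these data. If there were too many curves, the counting theorem would produce a path. A dimension count and the Ax--Schanuel theorem then place this path in a fixed proper subvariety.

The usual transcendence estimates for torsion points do not apply to Theorem~\ref{thm:order}, since intermediate Jacobians need not be algebraic. Instead we use Bloch's map to produce a Galois invariant element of $L\otimes\Q/\Z$. As $L$ has weight $-1$, such an element is controlled by the homotheties in the image of Galois. Homotheties exist by Bogomolov \cite{Bog}, but Zywina's effective open image theorem \cite{Zyw} depends on an auxiliary prime as well as on $M$. We argue by contradiction, and specialize a sequence of counterexamples to one representation over a field of characteristic zero. The isogeny theorem makes this representation semisimple, by the argument of Tate, Zarhin and Faltings as quantified in \cite{MW3}. Class field theory, used as in Silverberg's work \cite{Sil} on CM abelian varieties, then supplies the homotheties. The same specialization bounds the denominator of $\pi$. Richard and Yafaev \cite{RY} make a related use of semisimplicity modulo primes within a fixed Hecke orbit.

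\subsection*{Special subvarieties of $\M_g$}
The Zilber--Pink conjecture for variations of mixed Hodge structure \cite{Kli} predicts that $\M_g^{\alg}$ is not Zariski dense. We do not prove this. By Theorem~\ref{thm:main}, it is equivalent to a bound $h(C)\leq c\,[\Q([C]):\Q]^c$ for the algebraic points of $\M_g^{\alg}$ in some dense open set. By Theorem~\ref{thm:finite}, it remains to prove such a bound for Jacobians that lie on proper special subvarieties of $\mathcal A_g$ and are not of CM type.

\subsection*{Notation}
We regard $\Qbar$ as a subfield of $\C$. The letter $c$ denotes a constant depending only on $g$, whose value may change from line to line. For a principally polarized abelian variety $A$ we put $V=H_1(A(\C),\Z)$ and $\widehat V=V\otimes\Zhat$. The \emph{discriminant} of a lattice in $\End(V)$ is the absolute value of its discriminant for the form $\tr_V(xy)$. A Hodge structure of weight $-1$ has \emph{level one} if its only types are $(-1,0)$ and $(0,-1)$. Definable means definable in $\R_{\mathrm{an},\exp}$.

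\section{Transcendental parts of Abel--Jacobi classes}\label{sec:AJ}

Let $A$ be a principally polarized complex abelian variety and let $L=H^{2r-1}(A,\Z(r))$. The intermediate Jacobian is $L_\C/(F^0+L)=L_\R/L$. Since $A$ has torsion-free cohomology, an algebraically torsion cycle $z$ is homologically trivial and has a class $\AJ(z)\in L_\R/L$.

\begin{defn}
Write $L_\Q=L^{\mathrm{ab}}\oplus L^{\mathrm{tr}}$, where $L^{\mathrm{ab}}$ is the sum of the simple sub-Hodge structures of level one and $L^{\mathrm{tr}}$ is the sum of the others. The \emph{transcendental projector} $\pi$ is the projection onto $L^{\mathrm{tr}}$.
\end{defn}

Every Hodge endomorphism preserves both summands, and the summands are orthogonal for the Hodge metric. The class of an algebraically trivial cycle comes from the Jacobian of a curve, so it lies in the image of $L^{\mathrm{ab}}_\R$. Consequently, if $z$ is algebraically torsion and $\beta\in L_\R$ lifts $\AJ(z)$, then
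\begin{equation}\label{eq:rational}
\pi\beta\in L_\Q.
\end{equation}

Now assume that $A$ and its polarization are defined over a number field $K$, and put $\Gal_K=\Gal(\Qbar/K)$. Let $\s\subset\End(V_\Q)$ be the derived Lie algebra of the Hodge group of $A$, and let $\s_\Z=\s\cap\End(V)$.

\begin{lem}\label{lem:deligne}
The action of $\Gal_K$ normalizes $\s_\Z\otimes\Zhat$ and commutes with $\pi$.
\end{lem}
\begin{proof}
By \cite[Proposition~2.9 and Theorem~2.11]{Del}, $\Gal_K$ acts on the rational Hodge classes in each Tate-twisted tensor space, compatibly with their \'etale and de Rham components. It therefore normalizes the Hodge group over every $\Q_\ell$, which gives the first assertion. For $\sigma\in\Gal_K$, the conjugate $\sigma(\pi)$ is a Hodge projector. Its kernel has the same Hodge numbers as $\ker\pi$, because the Hodge filtration is defined over $K$. So this kernel is $L^{\mathrm{ab}}$, which has a unique Hodge complement, and $\sigma(\pi)=\pi$.
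\end{proof}

\begin{lem}\label{lem:bloch}
Let $z$ be an algebraically torsion cycle of codimension $r$ defined over $K$, and let $b\geq1$ be an integer with $b\pi\in\End(L)$. Then $(b\pi)(\AJ(z))$ lies in $(L\otimes\Q/\Z)^{\Gal_K}$.
\end{lem}
\begin{proof}
The algebraically trivial classes in $\CH^r(A_{\Qbar})$ form a divisible group. Hence $z=t+a$, with $t$ torsion in $\CH^r(A_{\Qbar})$ and $a$ algebraically trivial. Since $b\pi$ kills the Abel--Jacobi classes of algebraically trivial cycles, $(b\pi)\AJ(z)=(b\pi)\AJ(t)$. On torsion cycles, $\AJ$ agrees with Bloch's map to $H^{2r-1}(A_{\Qbar},\Q/\Z(r))=L\otimes\Q/\Z$ \cite[Proposition~3.7]{Blo}, which is Galois equivariant. For $\sigma\in\Gal_K$ the cycle $\sigma t-t=a-\sigma a$ is algebraically trivial. Lemma~\ref{lem:deligne} now gives
\[ \sigma\big((b\pi)\AJ(t)\big)=(b\pi)\AJ(\sigma t)=(b\pi)\AJ(t).\qedhere \]
\end{proof}

For $A=\Jac(C)$ and $r=g-1$ we have $L=(\bigwedge^3V)(-1)$. Let $\theta\in\bigwedge^2V$ be the class of $C$, and put
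\[ H=\big({\textstyle\bigwedge^3}V/\theta\wedge V\big)(-1),\qquad 2n=\operatorname{rank}H=\binom{2g}{3}-2g. \]
The image $\nu(C)\in H_\R/H$ of $\AJ(\Cer_e(C))$ does not depend on $e$. As $C$ varies it defines the Ceresa normal function $\nu$. Since $\theta\wedge V$ has level one, $\pi$ induces a projector of $H_\Q$ whose kernel has level one. We denote it by $\pi$ as well. We identify $H_\Q$ with the primitive part of $L_\Q$. It is an irreducible representation of $\Sp_{2g}$ with an invariant polarization.

\section{Isogeny estimates and unlikely intersections}\label{sec:tools}

In this section we state the results that we quote. The first is due to Masser and W\"ustholz. The polynomial dependence on the degree is made explicit by Gaudron and R\'emond.

\begin{thm}[{\cite{MW1,MW2}, \cite[Th\'eor\`eme~1.4]{GR1}, \cite{GR2}}]\label{thm:MW}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $M=M(A/K)$.
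\begin{enumerate}
\item If $B$ is $K$-isogenous to $A$, there is a $K$-isogeny $A\to B$ of degree at most $M^c$.
\item The discriminant of $\End_K(A)$ is at most $M^c$.
\end{enumerate}
\end{thm}

\begin{thm}[The matrix lemma, {\cite{Mas,Aut}}]\label{thm:matrix}
If $A/K$ is principally polarized and $\tau$ is a period matrix of $A$ in Siegel's fundamental domain $\mathfrak F_g$, then the entries of $\tau$ have absolute value at most $M(A/K)^c$.
\end{thm}

\begin{thm}[Semi-rational counting, {\cite[Corollary~7.2]{HP}}]\label{thm:HP}
Let $\mathcal R\subset\R^k\times\R^l$ be definable, with projections $p_1$ and $p_2$, and let $\varepsilon>0$. There is a constant $c(\mathcal R,\varepsilon)$ with the following property. Let $B\geq1$ and $\Xi\subset\mathcal R$. Suppose that $p_1(\Xi)$ consists of rational points of multiplicative height at most $B$, and that $\#p_2(\Xi)>c(\mathcal R,\varepsilon)B^\varepsilon$. Then there is a continuous path $\gamma\colon[0,1]\to\mathcal R$, real analytic on $(0,1)$, such that $p_1\gamma$ is semialgebraic, $p_2\gamma$ is nonconstant, and $p_2\gamma(0)\in p_2(\Xi)$.
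\end{thm}

\subsection{The period map of the Ceresa normal function}\label{sec:period}
Let $X$ be as in Theorem~\ref{thm:main}. Choose a smooth, affine, geometrically irreducible variety $S$ over a number field $k_0$, carrying a family of curves $C_s$ with level $3$ structure, such that the moduli map $S\to X$ is quasi-finite and dominant.

The normal function defines an admissible variation of mixed Hodge structure on $S$, which is an extension of $\Z$ by $H$. We take its direct sum with $V$. Since $H_\Q$ is irreducible and nontrivial and $\nu$ is nontorsion, the algebraic monodromy group is $\mathbf G=H_\Q\rtimes\Sp_{2g}$ \cite[Section~2.2]{KT}. The period domain is
\[ \D=\{(\tau,u):\tau\in\mathfrak H_g,\ u\in H_\C/F^0_\tau\}\cong\mathfrak H_g\times H_\R. \]
It is open in the algebraic variety $\check\D$ of pairs $(F,u)$, where $F$ is the filtration defined by a Lagrangian subspace of $V_\C$ and $u\in H_\C/F^0$.

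Fix a basis of $H$. Let $\mathcal F$ be the set of $(s,\tau,\beta)\in S(\C)\times\mathfrak F_g\times[0,1]^{2n}$ such that, in some symplectic basis, $\tau$ is the period matrix of $C_s$ and $\beta$ lifts $\nu(C_s)$. The set $\mathcal F$ surjects onto $S(\C)$ with countable fibers. It is definable, by the definability of pure and mixed period maps \cite{BKT,BBKT}.

For an irreducible subvariety $Y\subset S_\C$, let $\D_Y\subset\D$ be the orbit of a period point of $Y$ under the connected algebraic monodromy group of $Y$. Put $\delta(Y)=\dim\D_Y-\dim Y$. Since $\dim S\leq\dim\mathfrak H_g$, we have
\begin{equation}\label{eq:defect}
\delta(S)\geq n.
\end{equation}

\begin{thm}[Ax--Schanuel, {\cite{Chi,GK}}]\label{thm:AS}
Let $\Delta\to S(\C)$ be a nonconstant holomorphic map from a disc, and let $Y$ be the Zariski closure of its image. If a branch of the period map sends $\Delta$ into an algebraic subset $Z\subset\check\D$, then $\delta(Y)\leq\dim Z-1$.
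\end{thm}

A subvariety $Y$ is \emph{weakly special} if it is maximal among irreducible subvarieties with its connected algebraic monodromy group. It is \emph{monodromically atypical} if in addition $\delta(Y)<\delta(S)$.

\begin{thm}[Geometric Zilber--Pink, {\cite[Theorem~7.1]{BU}}, see {\cite[Section~2.1]{KT}}]\label{thm:BU}
There are finitely many triples $(\mathbf G_j,\D_j,\mathbf N_j)$, where $(\mathbf G_j,\D_j)$ is a Hodge subdatum of the generic Hodge datum and $\mathbf N_j$ is normal in $\mathbf G_j$, with the following property. Up to the action of monodromy, every maximal monodromically atypical subvariety has, for some $j$, its periods in $\D_j$ and algebraic monodromy group $\mathbf N_j$.
\end{thm}

The next consequence follows the argument of \cite{KT}.

\begin{cor}\label{cor:anomalous}
There is a proper closed subset $S'\subset S_\C$ that contains every irreducible subvariety $Y$ with $\dim Y>0$ and $\delta(Y)<\delta(S)$.
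\end{cor}
\begin{proof}
Enlarging $Y$ without changing its monodromy group does not increase $\delta(Y)$. So we may assume that $Y$ is maximal monodromically atypical. The points of $S$ whose periods lie in one of the finitely many $\D_j\neq\D$ form a proper closed subset $S'$. Suppose that $Y$ belongs to a triple with $\D_j=\D$. Then $\mathbf N_j$ is normal in $\mathbf G$. It acts nontrivially on $V$, since otherwise the Jacobians would be constant along $Y$, contrary to Torelli's theorem. Hence $\mathbf N_j$ surjects onto $\Sp_{2g}$ and contains $[\mathbf N_j,H_\Q]=H_\Q$. This forces $Y=S$, which is not atypical.
\end{proof}

\section{Galois representations modulo large integers}\label{sec:galois}

In this section we prove Theorem~\ref{thm:order}. Let $F$ be the center of $\End(A_{\Qbar})\otimes\Q$. Let $K^*\subset\Qbar$ be the field generated by $\sqrt{-1}$ and by the images of all homomorphisms $F\to\Qbar$. Replacing $K$ by an extension of degree bounded in terms of $g$ increases $M$ by at most a bounded power. We may therefore assume throughout that $K\supset K^*$ and that all endomorphisms of $A$ are defined over $K$.

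\subsection{Specializing a sequence of abelian varieties}\label{sec:kappa}
We shall twice need to bound a positive integer $N$ attached to $A/K$ by $M^c$. If there is no such bound, we can find a sequence $A_i/K_i$ of principally polarized abelian varieties of dimension $g$ whose integers satisfy $N_i>M_i^{\,i}$. After passing to a subsequence, the ranks of $\End(A_i)$ and of $\s_{i,\Z}$ are constant. Choose symplectic bases, so that every $H_1(A_i(\C),\Z)$ is identified with one lattice $V$.

Call a sequence $(b_i)$ of positive integers \emph{moderate} if $b_i\leq M_i^k$ for some $k$ and all $i$. Let $R$ be the ring obtained from $\prod_i\Zhat$ by inverting all moderate sequences. It is a $\Q$-subalgebra of $\prod_i\mathbb A_f$, where $\mathbb A_f=\Zhat\otimes\Q$. The element $N=(N_i)$ is not a unit of $R$, since otherwise it would divide a moderate sequence term by term. Choose a maximal ideal containing $N$, and let $\kappa$ be its residue field. Then
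\[ \operatorname{char}\kappa=0,\qquad N=0\text{ in }\kappa,\qquad\text{and moderate sequences are nonzero in }\kappa. \]

Let $\Gamma_i\subset\GSp(\widehat V)$ be the product, over all primes $\ell$, of the $\ell$-adic images of $\Gal_{K_i}$. The group $\Gamma=\prod_i\Gamma_i$ acts on $V_\kappa$. Put
\[ E=\Big(\prod_i\End(A_i)\Big)\otimes_{\prod_i\Z}R. \]
By Theorem~\ref{thm:MW}(2), the trace form of this free $R$-algebra has unit discriminant. Hence $E$ is separable over $R$, and $E_\kappa$ is a semisimple subalgebra of $\End(V_\kappa)$ that commutes with $\Gamma$.

\begin{lem}\label{lem:semisimple}
Every $\Gamma$-stable subspace of $V_\kappa$ is the image of an idempotent of $E_\kappa$. The commutant of $\Gamma$ in $\End(V_\kappa)$ is $E_\kappa$.
\end{lem}
\begin{proof}
Let $P\subset V_\kappa$ be $\Gamma$-stable. It is spanned by the images of finitely many elements $x^{(j)}=(x_i^{(j)})_i$ of $\prod_i\widehat V$. Let $\Lambda_i\subset\widehat V$ be the $\Zhat[\Gamma_i]$-submodule generated by $N_i\widehat V$ and the $x_i^{(j)}$. Apply Nakayama's lemma at each $\ell$. Since $\Gamma_i$ is a product over $\ell$, we find $4g^2$ elements of $\Gamma_i$ that span the $\Zhat$-algebra generated by $\Gamma_i$. As $i$ varies they form $4g^2$ elements of $\Gamma$. Since $N=0$ in $\kappa$, it follows that the image of $\prod_i\Lambda_i$ in $V_\kappa$ lies in $P$ and spans it.

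The submodule $\Lambda_i$ is open and Galois stable. So it is the image of the Tate module of some $B_i$ under a $K_i$-isogeny $B_i\to A_i$. By Theorem~\ref{thm:MW}(1) there are isogenies $A_i\to B_i$ whose degrees $b_i$ form a moderate sequence. The composites $f_i\in\End(A_i)$ satisfy
\[ b_i\Lambda_i\subset f_i\widehat V\subset\Lambda_i. \]
Hence $P=fV_\kappa$ for $f=(f_i)\in E_\kappa$. The right ideal $fE_\kappa$ is generated by an idempotent, and this idempotent has image $P$.

Now let $\phi\in\End(V_\kappa)$ commute with $\Gamma$. The same argument, applied to the $A_i^2$, shows that the graph of $\phi$ is the image of an element of $M_2(E_\kappa)$. So every endomorphism commuting with $E_\kappa$ preserves this graph, and therefore commutes with $\phi$. The double centralizer theorem gives $\phi\in E_\kappa$.
\end{proof}

\subsection{Homotheties}
We first compute determinants for a single abelian variety $A/K$. We write $\det_F$ for the $F$-linear determinant, taken separately over each field factor of $F$.

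\begin{lem}\label{lem:det}
There is an integer $q\geq1$, depending only on $g$, and a subgroup $U_A\subset\Zhat^\times$ of index at most $[K:\Q]$, with the following property. For every $u\in U_A$ there is $\sigma\in\Gal_K$ such that $\det_F(\sigma)=\det_F(u^q)$ on $V\otimes\mathbb A_f$.
\end{lem}
\begin{proof}
The character $\sigma\mapsto\det_F(\sigma)$ is an $F$-rational compatible system \cite[Chapter~II]{Rib}. It is Hodge--Tate, so it comes from an algebraic Hecke character, whose type is given by $\Lie A$ \cite[Chapters~II and~III]{Ser}. Concretely, with a suitable normalization of the Artin map, if $\sigma$ corresponds to a finite id\`ele $x$ of $K$, then
\begin{equation}\label{eq:hecke}
{\det}_F(\sigma)\in F^\times\cdot{\det}_F(x\mid\Lie A\otimes_\Q\mathbb A_f)^{-1}.
\end{equation}
As $K^*$ splits $F$, we have $\Lie A\cong\Phi\otimes_{K^*}K$ for some $F\otimes K^*$-module $\Phi$. Thus $\det_F(x\mid\Lie A)=\det_F(N_{K/K^*}x\mid\Phi)$. Write $[K^*:\Q]=2m$. A count of dimensions shows that $\Phi\cong V_\Q^{\oplus m}$ as an $F$-module.

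Let $U_A$ be the group of $u\in\Zhat^\times$ that lie in $(K^*)^\times N_{K/K^*}(\mathbb A_{K,f}^\times)$. By class field theory its index is at most $[K:K^*]$. Given $u\in U_A$, choose $x$ with $uN_{K/K^*}x\in(K^*)^\times$. Then \eqref{eq:hecke} gives $\sigma\in\Gal_K$ and $\mu\in F^\times$ with
\[ {\det}_F(\sigma)=\mu\cdot{\det}_F(u^m)\quad\text{on }V\otimes\mathbb A_f. \]
Both determinants lie in compact groups, so $\mu$ is a unit. The polarization shows that $\det_F(\sigma)\overline{\det_F(\sigma)}=\det_F(\chi(\sigma))$, where $\chi$ is the cyclotomic character. Hence, in each field factor of $F$, the element $\mu\bar\mu$ lies in $\Zhat^\times$, and so it equals $\pm1$. Each factor is totally real or CM, so Kronecker's theorem shows that $\mu$ is a root of unity. Its order and $m$ are bounded in terms of $g$. A bounded power of $\sigma$ therefore has the required property.
\end{proof}

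We return to the sequence of Section~\ref{sec:kappa}. Let $G\subset\GSp(V_\kappa)$ be the Zariski closure of the image of $\Gamma$.

\begin{prop}\label{prop:homothety}
The Lie algebra of $G$ contains the identity of $V_\kappa$.
\end{prop}
\begin{proof}
Let $O$ be the center of $E$. Since $E$ is separable, $O$ is finite \'etale over $R$, its formation commutes with base change, and $V_R$ is a faithful projective $O$-module. Let $\mathbb T$ be the torus of units of $O_\kappa$. The $O$-linear determinant defines a homomorphism $\det_O\colon G\to\mathbb T$ and an isogeny $\det_O\colon\mathbb T\to\mathbb T$.

We claim that $\det_O(a)\in\det_O(G)$ for infinitely many scalars $a\in\kappa^\times$. Fix $k\geq1$. Let $t$ be a positive integer such that $u^{qk}\equiv1\pmod t$ for all $u\in U_{A_i}$. Counting the elements of $(\Z/t\Z)^\times$ killed by $qk$ gives
\[ \varphi(t)\leq2\,(qk)^{\omega(t)}\,[K_i:\Q], \]
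where $\varphi$ is Euler's function and $\omega(t)$ is the number of primes dividing $t$. Hence $t\ll_{g,k}[K_i:\Q]^2$. There is thus a largest such integer $t_i$, and the sequence $(t_i)$ is moderate.

By maximality, for each prime $\ell$ some $u\in U_{A_i}$ satisfies $v_\ell(u^{qk}-1)=v_\ell(t_i)$. Apply Lemma~\ref{lem:det} to this $u$ and keep only the $\ell$-components. Doing this for every $\ell$, we obtain $\gamma_i\in\Gamma_i$ and $a_i\in\Zhat^\times$ with
\[ {\det}_{F_i}(\gamma_i)={\det}_{F_i}(a_i),\qquad a_i^k-1\in t_i\Zhat^\times. \]
As $R$ embeds in $\prod_i\mathbb A_f$, the elements $\gamma=(\gamma_i)$ and $a=(a_i)$ satisfy $\det_O(\gamma)=\det_O(a)$. Moreover $a^k\neq1$ in $\kappa$. The scalars in the claim form a group, and $k$ is arbitrary, so the claim follows.

By the claim, $d\det_O(1)=d\det_O(y)$ for some $y\in\Lie G$. The group $G$ is reductive, though possibly disconnected, because it has a faithful semisimple representation by Lemma~\ref{lem:semisimple}. The map $d\det_O$ is invariant under conjugation by $G$. We may therefore replace $y$ by its projection to the $G$-invariants of $\Lie G$. Then $y\in E_\kappa$ by Lemma~\ref{lem:semisimple}. It also commutes with $E_\kappa$, so $y\in O_\kappa=\Lie\mathbb T$. Since $d\det_O$ is injective on $\Lie\mathbb T$, we conclude that $y=1$.
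\end{proof}

\begin{cor}\label{cor:invariants}
The group $(L\otimes\Q/\Z)^{\Gal_K}$ has exponent at most $M^c$.
\end{cor}
\begin{proof}
It suffices to bound the order of each element. If there is no such bound, take a sequence as in Section~\ref{sec:kappa} together with invariant elements $\xi_i/N_i$ of exact order $N_i$, where $\xi_i\in L$. The coordinates of $\xi_i$ generate the unit ideal modulo $N_i$, so $\xi=(\xi_i)$ is nonzero in $L_\kappa$. Working one prime at a time, we have $\gamma\xi_i\equiv\xi_i\pmod{N_i}$ for all $\gamma\in\Gamma_i$. Hence $G$ fixes $\xi$, and $\Lie G$ kills it.

The group $\GSp(V)$ acts on $L$ through $\bigwedge^{2r-1}V^\vee$ twisted by the $r$th power of the multiplier. A scalar $a$ therefore acts by $a^{-(2r-1)}a^{2r}=a$. Proposition~\ref{prop:homothety} now gives $\xi=0$, a contradiction.
\end{proof}

\subsection{The denominator of the transcendental projector}
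The projector $\pi$ depends on the full Hodge group of $A$, which is not in general determined by $\End(A)$. The following lemma controls the Hodge group without assuming the Mumford--Tate conjecture.

\begin{lem}\label{lem:hodgegroup}
The discriminant of $\s_\Z$ is at most $M^c$.
\end{lem}
\begin{proof}
The discriminant is nonzero because $\s$ is semisimple. Suppose that there is no such bound, and apply Section~\ref{sec:kappa} with $N_i$ the discriminant of $\s_{i,\Z}$. These lattices are saturated in $\End(V)$, so they specialize to a Lie subalgebra $\s_\kappa\subset\End(V_\kappa)$ of the same dimension. It commutes with $E_\kappa$, and $\Gamma$ normalizes it by Lemma~\ref{lem:deligne}. Since $N=0$ in $\kappa$, the radical $\mathfrak r$ of the trace form on $\s_\kappa$ is nonzero.

We first show that an ideal $\mathfrak n\subset\s_\kappa$ is zero if it is normalized by $\Gamma$ and consists of nilpotent endomorphisms. The common kernel of $\mathfrak n$ on $V_\kappa$ is $\Gamma$-stable. By Lemma~\ref{lem:semisimple} it equals $fV_\kappa$ for an idempotent $f\in E_\kappa$. The complement $(1-f)V_\kappa$ is $\mathfrak n$-stable and has no nonzero vector killed by $\mathfrak n$. By Engel's theorem it is zero, so $\mathfrak n=0$.

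By Cartan's criterion, $\mathfrak r$ is a solvable ideal. So $[\s_\kappa,\mathfrak r]$ consists of nilpotent endomorphisms, and it is zero by the previous paragraph. Thus $\mathfrak r$ is central. To reach a contradiction, it suffices to show that every central element of $\s_\kappa$ is nilpotent.

There are finitely many isomorphism classes of pairs $(\s_{i,\C},V_\C)$. In each of them, every weight is a rational combination of roots. So there is a finite set $\mathcal L$ of rational linear forms in $\dim\s_i$ variables, independent of $i$ and stable under permutation of the variables, such that
\[ \prod_{l\in\mathcal L}\big(x-l(y)\big)^{2g}=0\quad\text{in }\End(V_\C) \]
whenever $x\in\s_{i,\C}$ and $y$ is the list of eigenvalues of $\ad x$ on $\s_{i,\C}$. By symmetry, the left side is a fixed rational polynomial in $x$ and in the coefficients of the characteristic polynomial of $\ad x$. In a basis of $\s_{i,\Z}$ this is a polynomial identity in the coordinates of $x$. It holds for all $i$, hence over $R$, and hence over $\kappa$. If $\ad x=0$, it says that $x$ is nilpotent.
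\end{proof}

\begin{prop}\label{prop:projector}
There is an integer $1\leq b\leq M^c$ with $b\pi\in\End(L)$.
\end{prop}
\begin{proof}
Let $\mathfrak u_\Z\subset\End(A)$ be the $(-1)$-eigenspace of the Rosati involution. This involution is an isometry of $\End(A)$, so $\mathfrak u_\Z$ has discriminant at most $M^c$ by Theorem~\ref{thm:MW}(2). The Lie algebras $\s$ and $\mathfrak u=\mathfrak u_\Z\otimes\Q$ commute. They are orthogonal for the trace form because $\s=[\s,\s]$. By Lemma~\ref{lem:hodgegroup}, the lattice $\s_\Z\oplus\mathfrak u_\Z$ in $\g=\s\oplus\mathfrak u$ has discriminant $D\leq M^c$. The algebra $\g$ contains the Lie algebra of the Hodge group, since the center of the latter lies in $\mathfrak u$.

Let $\Omega$ be the Casimir operator of $\g$ for the form $\tr_V$, acting on $\End(L_\Q)$. Then $D\Omega$ preserves $\End(L)$. The algebra $\g_\C$ is stable under taking adjoints for the Hodge metric, so we may write $\Omega=-\sum x_j^2$ for a basis of skew-Hermitian operators $x_j$. Hence $\Omega$ is diagonalizable, and its kernel is the commutant $\mathcal B$ of $\g$ in $\End(L_\Q)$.

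The algebra $\s$ is semisimple, and $\mathfrak u_\C$ is a product of classical Lie algebras acting on $V_\C$ through their standard representations and the duals of these. So there are finitely many isomorphism classes of pairs $(\g_\C,V_\C)$, and the characteristic polynomial of $\Omega$ belongs to a finite set depending only on $g$. The spectral projector $\Pi$ onto $\mathcal B$ is therefore one of finitely many rational polynomials in $\Omega$. It follows that $b\Pi$ preserves $\End(L)$ for some $1\leq b\leq M^c$. Also, $\Pi$ is self-adjoint for $\tr_L$.

Both $\s$ and $\mathfrak u$ preserve $L^{\mathrm{ab}}$ and $L^{\mathrm{tr}}$, so $\pi\in\mathcal B$. Every $x\in\mathcal B\cap\End(L)$ is a Hodge endomorphism. It therefore preserves the lattice $L\cap L^{\mathrm{tr}}$, and $\tr_L(\pi x)$ is an integer. For every $y\in\End(L)$ we obtain
\[ \tr_L(b\pi\cdot y)=\tr_L(\pi\cdot b\Pi(y))\in\Z. \]
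The trace form on $\End(L)$ is unimodular, so $b\pi\in\End(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $b_1$ be the integer of Proposition~\ref{prop:projector}, and let $b_2$ be the exponent in Corollary~\ref{cor:invariants}. By Lemma~\ref{lem:bloch}, $b_2$ kills $(b_1\pi)(\AJ(z))$. Take $b=b_1b_2$.
\end{proof}

\section{Curves with algebraically torsion Ceresa cycle are sparse}\label{sec:count}

We use the notation of Section~\ref{sec:period}. For a subspace $W\subset H_\C$ and a vector $\lambda\in H_\C$, define the constructible set
\[ Z(W,\lambda)=\{(F,u)\in\check\D: W\subset F^{-1}H_\C,\quad u\in(\lambda+W+F^0)/F^0\}. \]
A larger $W$ weakens the condition on $u$, but it strengthens the condition on $F$. The next lemma shows that the second effect always compensates for the first.

\begin{lem}\label{lem:dimension}
For all $W$ and $\lambda$ we have $\dim Z(W,\lambda)\leq n-1$.
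\end{lem}
\begin{proof}
Fix $k\geq0$. Let $Z_k$ be the variety of those $F$ with $W\subset F^{-1}$ and $\dim(W+F^0)/F^0=k$. The part of $Z(W,\lambda)$ above $Z_k$ has dimension $\dim Z_k+k$. Let $F$ be a smooth point of $Z_k$, corresponding to a Lagrangian $P\subset V_\C$, and let $\mathfrak a\subset\Sym^2P^\vee$ be the tangent space there.

For the polarization of $H$ we have $(F^0)^\perp=F^0$ and $(F^{-1})^\perp=F^1=\bigwedge^3P$. So $F^1\subset W^\perp$ along $Z_k$, and $\dim(W^\perp\cap F^0)=n-k$. Differentiating the inclusion gives
\[ \mathfrak a\cdot F^1\subset(W^\perp\cap F^0)/F^1, \]
and the space on the right has dimension $n-k-\binom g3$.

Choose linearly independent vectors $v_1,v_2,v_3\in P$. Regard $\xi\in\Sym^2P^\vee$ as a map $P\to P^\vee=V_\C/P$. It sends $v_1\wedge v_2\wedge v_3$ to
\[ (v_2\wedge v_3)\otimes\xi v_1+(v_3\wedge v_1)\otimes\xi v_2+(v_1\wedge v_2)\otimes\xi v_3\in F^0/F^1\subset{\textstyle\bigwedge^2}P\otimes P^\vee. \]
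This vanishes only if $\xi v_1=\xi v_2=\xi v_3=0$, and such $\xi$ form a space of dimension $\binom{g-2}2$. Therefore
\[ \dim\mathfrak a+k\leq n-\binom g3+\binom{g-2}2\leq n-1.\qedhere \]
\end{proof}

Consider the definable set
\[ \mathcal R=\big\{\big((\pi,\lambda),(s,\tau,\beta)\big)\in(\End(H_\R)\times H_\R)\times\mathcal F:(F_\tau,\beta\bmod F^0_\tau)\in Z(\ker\pi_\C,\lambda)\big\}. \]
We say that $s\in S(\C)$ has \emph{complexity at most $B$} if it occurs in a point of $\mathcal R$ at which $(\pi,\lambda)$ is rational of multiplicative height at most $B$. Let $S'$ be the subset given by Corollary~\ref{cor:anomalous}.

\begin{prop}\label{prop:count}
For every $\varepsilon>0$, the number of points of $S(\C)\setminus S'$ of complexity at most $B$ is $O_\varepsilon(B^\varepsilon)$.
\end{prop}
\begin{proof}
Otherwise Theorem~\ref{thm:HP} gives a path $\big((\pi(t),\lambda(t)),(s(t),\tau(t),\beta(t))\big)$ in $\mathcal R$ with $s(0)\notin S'$. The function $s(t)$ is nonconstant, because the fibers of $\mathcal F\to S(\C)$ are countable. The semialgebraic path $(\pi(t),\lambda(t))$ lies in a complex algebraic set $\mathcal C$ of dimension at most $1$. Let $Z\subset\check\D$ be the Zariski closure of the union of the sets $Z(\ker\pi,\lambda)$ over all $(\pi,\lambda)\in\mathcal C$. By Lemma~\ref{lem:dimension}, $\dim Z\leq n$.

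Near a point of $(0,1)$, the function $s(t)$ extends to a nonconstant holomorphic map on a disc. The continuous lift $(\tau(t),\beta(t))$ agrees with a branch of the period map on a real interval. This branch sends the interval, and hence the whole disc, into $Z$. Let $Y$ be the Zariski closure of the image of the disc. Theorem~\ref{thm:AS} and \eqref{eq:defect} give
\[ \delta(Y)\leq n-1<\delta(S), \]
so $Y\subset S'$. By analyticity $s(t)\in Y$ for all $t\in(0,1)$. By continuity $s(0)\in Y$, which is a contradiction.
\end{proof}

Let $\Sigma\subset S(\C)$ be the preimage of $\M_g^{\alg}$. It is stable under $\operatorname{Aut}(\C/k_0)$. For $s\in S(\Qbar)$ put $d(s)=[k_0(s):\Q]$ and $M(s)=\max\{2,d(s),h(C_s)\}$.

\begin{lem}\label{lem:complexity}
Every $s\in\Sigma$ has finite complexity. If $s\in\Sigma\cap S(\Qbar)$, then its complexity is at most $M(s)^c$.
\end{lem}
\begin{proof}
Choose $(s,\tau,\beta)\in\mathcal F$. Let $\pi$ be the transcendental projector on $H_\Q$, and put $\lambda=\pi\beta$. Then $\ker\pi_\C\subset F^{-1}$ and $\beta-\lambda\in\ker\pi_\R$, so we have a point of $\mathcal R$. By \eqref{eq:rational}, $\lambda$ is rational.

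Suppose that $s$ is algebraic. The curve $C_s$ has a point $e$ over an extension of $k_0(s)$ of degree at most $2g-2$. Theorem~\ref{thm:order}, applied to $\Cer_e(C_s)$, gives $b\leq M(s)^c$ with $b\pi\in\End(H)$ and $b\lambda\in H$. It remains to bound the absolute values of the entries. On $\mathfrak F_g$ the eigenvalues of $\operatorname{Im}\tau$ are bounded away from zero. By Theorem~\ref{thm:matrix}, the Hodge metric on $\bigwedge^3V_\R$ is therefore within a factor $M(s)^c$ of the standard metric. The transcendental projector is orthogonal for the Hodge metric, so its entries are at most $M(s)^c$ in absolute value. The same then holds for $\lambda$, since $\beta\in[0,1]^{2n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Zariski closure of $S'(\C)\cap S(\Qbar)$ is a proper closed subset defined over $\Qbar$. Let $S''$ be the union of its finitely many conjugates over $k_0$, and put $S^\circ=S\setminus S''$. Let $U\subset X$ be a dense open subset, defined over $\Qbar$, that is contained in the image of $S^\circ$. It suffices to prove the three assertions for $\Sigma\cap S^\circ(\C)$.

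By Proposition~\ref{prop:count} and Lemma~\ref{lem:complexity}, the set $\Sigma\setminus S'$ is countable. Let $s\in\Sigma$ be a point that is not algebraic, and let $Y$ be its Zariski closure over $\Qbar$. Every $\Qbar$-generic point of $Y$ is conjugate to $s$, and so lies in $\Sigma$. If $Y\not\subset S'$, then uncountably many of these points lie outside $S'$, which is impossible. Hence $Y\subset S'$. Since algebraic points are dense in $Y$, we get $s\in Y\subset S''$. This proves (1).

Put $\Sigma^\circ=\Sigma\cap S^\circ(\Qbar)$. This set is disjoint from $S'$, so Proposition~\ref{prop:count} and Lemma~\ref{lem:complexity} give
\begin{equation}\label{eq:count}
\#\{s\in\Sigma^\circ:M(s)\leq B\}\ll_\varepsilon B^\varepsilon.
\end{equation}
The set $\Sigma^\circ$ is stable under $\Gal(\Qbar/k_0)$, and $M(s)$ is constant on each orbit. Applying \eqref{eq:count} with $B=M(s)$ gives $d(s)\ll_\varepsilon M(s)^\varepsilon$. For $\varepsilon<1$ this implies
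\[ d(s)\ll_\varepsilon\max\{1,h(C_s)\}^\varepsilon, \]
which proves (3). In particular, $h(C_s)\leq T$ implies $M(s)\ll T$. Assertion (2) now follows from \eqref{eq:count}.
\end{proof}

\section{Finiteness from height bounds}\label{sec:finite}

Let $\Delta_C\in\CH^2(C^3)$ be the Gross--Schoen cycle, based at a divisor $e$ with $(2g-2)e$ canonical. It is torsion, or algebraically torsion, exactly when $\Cer(C)$ is. Its Abel--Jacobi class is torsion exactly when $\nu(C)$ is torsion. For these facts see \cite{CvG}, \cite[Section~1.5]{Zha} and \cite[Section~3]{GZ}.

\begin{thm}[{\cite[Theorem~1.1]{GZ}}]\label{thm:GZ}
For $g\geq3$ there are a dense open subset $\M_g^{\amp}\subset\M_g$ and constants $c_1,c_2>0$ such that the Beilinson--Bloch height satisfies
\[ \langle\Delta_C,\Delta_C\rangle\geq c_1h(C)-c_2\qquad\text{for all }[C]\in\M_g^{\amp}(\Qbar). \]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
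Apply Theorem~\ref{thm:main} with $X=\M_g$, and shrink $U$ so that $U\subset\M_g^{\amp}$. Every $[C]\in U(\C)\cap\M_g^{\alg}$ is defined over $\Qbar$.

Suppose first that $\nu(C)$ is torsion. With rational coefficients we can write $\Delta_C=\Psi_*D$, where $D$ is a divisor of degree zero on a curve $C'$ over $\Qbar$ and $\Psi$ is a correspondence. The class $\Psi^*\Delta_C\in\Jac(C')$ is the image of $\AJ(\Delta_C)$, so it is torsion. The projection formula for heights \cite[Section~4]{Bei} gives
\[ \langle\Delta_C,\Delta_C\rangle=\langle D,\Psi^*\Delta_C\rangle=0. \]
By Theorem~\ref{thm:GZ} these curves have bounded height. By Theorem~\ref{thm:main}(2) there are finitely many of them, and we remove them from $U$.

If $\Cer(C)$ is torsion, then $[C]\in\M_g^{\alg}$ and $\nu(C)$ is torsion. This proves (1). If $C$ is Hodge generic, then $H_\Q$ is a simple Hodge structure that is not of level one, so $\pi=1$ on $H_\Q$. For such a curve in $\M_g^{\alg}$, the class $\nu(C)$ is torsion by \eqref{eq:rational}. This proves (2).

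For (3), we may assume that $A_0$ is defined over $\Qbar$, since otherwise there are no such curves. Let $C$ be one of the curves in question, and put $T=\max\{2,h(C)\}$. By Theorem~\ref{thm:main}(3) there is a number field $K$ of degree $O(T)$ over which $J$, $A_0$ and all endomorphisms of $J\times A_0$ are defined. Then $J$ is $K$-isogenous to $A_0\times\prod_jB_j$, where each $B_j$ is a simple CM abelian variety whose endomorphism ring is a maximal order $O_j$. By Theorem~\ref{thm:MW}(1) we may choose the isogeny to have degree $T^{O(1)}$. Faltings's isogeny formula then gives
\[ h(C)=h(A_0)+\sum_jh(B_j)+O(\log T). \]
Faltings heights are bounded below, so $h(B_j)=O(T)$. By Theorem~\ref{thm:MW}(2), the discriminant of $O_j$ is $T^{O(1)}$. The averaged Colmez formula implies $h(B_j)\ll_\varepsilon|\operatorname{disc}O_j|^\varepsilon$ \cite[Corollary~3.3]{Tsi}. Taking $\varepsilon$ small, we obtain $T\ll T^{1/2}$. Hence $T$ is bounded, and Theorem~\ref{thm:main}(2) gives the finiteness.
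\end{proof}

\end{document}
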